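# Dimension and irreducibility of Brill–Noether loci

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Brill–Noether locus $\mathcal M^r_{g,d}$, with $d\le g-1$, is irreducible of codimension $-\rho$ whenever $0<-\rho\le g/(r+5000)$. The same holds uniformly in $r$ for $0<-\rho\le(\sqrt2-o(1))\sqrt g$. In large genus this covers all maximal Brill–Noether loci, and so determines the irreducible components of the locus of Brill–Noether special curves. We also prove that the Hilbert scheme of smooth curves in $\mathbb P^r$ is smooth of the expected dimension away from a locus in $\mathcal M_g$ of codimension greater than $g/(r+5000)$.

## Introduction

We work over $\mathbb C$. Let $\rho=g-(r+1)(g-d+r)$. Let $\mathcal G^r_d\to\mathcal M_g$ be the universal space of linear series and $\mathcal M^r_{g,d}$ its image. When $\rho$ is negative but not too negative, one expects $\mathcal M^r_{g,d}$ to be irreducible of codimension $-\rho$. The following was known; see the survey [Vo].

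* Every component has codimension at most $-\rho$ (Steffen [St]).
* For $\rho=-1$ the locus is an irreducible divisor, and for $\rho=-2$ it has pure codimension two (Eisenbud–Harris [EH3], with [St]). For $\rho=-3$ and $g\ge12$ it has pure codimension three (Edidin [Ed]).
* For $-g+3\le\rho<0$, *some* component has the expected dimension (Pflueger [Pf2]).
* For $r\le2$, Hurwitz spaces and Severi varieties give irreducibility results; see Haburcak–Teixidor i Bigas [HT], who also give reducible examples.
* Auel, Haburcak and Knutsen [AHK] determined the loci that are maximal under inclusion. For $g\ge10$, each of these has *some* component whose general curve has no other series with $\rho<0$, apart from the Serre dual.

Thus for arbitrary $r$, equidimensionality was known only for $\rho\ge-3$, and irreducibility only for $\rho=-1$. A related conjecture of Harris ([Ha], [HM, §1E]) predicts a function $\beta(g)$, growing linearly, such that every component of the Hilbert scheme of smooth nondegenerate curves whose image in $\mathcal M_g$ has codimension at most $\beta(g)$ has the expected dimension.

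For integers $r,c\ge1$ put $F(r,c)=\min\{rc,\ \tfrac12c^2+5c^{3/2}\}$, and consider the condition
$$g\ \ge\ F(r,c)+5000\,c.\tag{$*$}$$

**Theorem A.** *Assume $(*)$. There is a closed subset of $\mathcal M_g$ of codimension greater than $c$ over whose complement $\mathcal G^r_d$ is smooth of dimension $3g-3+\rho$, or empty, for every $d$. Every nondegenerate embedding $C\subset\mathbb P^r$ of a curve in this complement has $H^1(N_C)=0$.*

This proves Harris's conjecture for each fixed $r$, with $\beta(g)=g/(r+5000)$.

**Theorem B.** *Let $r\ge1$, $d\le g-1$ and $\rho<0$, and assume $(*)$ for $c=-\rho$. Then $\mathcal M^r_{g,d}$ is irreducible of codimension $-\rho$.*

For $g\ge10$ there is one maximal locus for each $r\ge1$ with $r(r+1)\le g$ [AHK]. It has $-\rho=r+1-(g\bmod (r+1))\le\sqrt g+1$. Hence Theorem B and [AHK, Theorem 1] give the following.

**Corollary C.** *For all sufficiently large $g$, the locus of Brill–Noether special curves in $\mathcal M_g$ has exactly one irreducible component for each $r\ge1$ with $r(r+1)\le g$. This component has codimension $r+1-(g\bmod(r+1))$. Its general curve has a series with $\rho<0$ and $d\le g-1$ for exactly one pair $(r,d)$.*

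We also obtain a bound with no restriction on $\rho$.

**Theorem D.** *Let $g\ge3$, and let $C$ be the general member of any subvariety of $\mathcal M_g$ of codimension $c$. Every line bundle on $C$ with $h^0,h^1\ge\ell\ge1$ satisfies $h^0+h^1\le c+\ell+g/\ell$. In particular, for $d\le g-1$ every component of $\mathcal M^r_{g,d}$ has codimension at least $-\rho/(r+1)$.*

The constant $5000$ is not optimized. We do not obtain a bound that is both linear in $g$ and independent of $r$.

**Method.** A subvariety of small codimension in $\mathcal M_g$ has nonzero cohomology class (§2). By Harer stability it therefore degenerates to curves consisting of a curve of small genus and a long chain of elliptic curves. The obstructions to smoothness on the small curve form a family of bounded size (§3), and each elliptic curve makes that family smaller (§§4–5). Smoothness then allows an induction that proves irreducibility (§6).

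Positivity of the Chern form of $\lambda_g$ was exploited by Keel and Sadun [KS]. Following the order of a tensor along a chain is the idea of Eisenbud and Harris's proof of the Petri theorem [EH1]. The use of torsion points in §6 goes back to [EH3] and [Pf1].

Moduli spaces are stacks, subvarieties are closed and irreducible, and cohomology has rational coefficients.

## 1. Types and obstructions

Let $(C,p)$ be a smooth pointed curve of genus $g$, let $L\in\operatorname{Pic}^{g-1}(C)$, and put $L^\dagger=K_C\otimes L^{-1}$. By Riemann–Roch, the orders at $p$ of the sections of $L$ over $C\setminus p$ are the numbers $\alpha_i-i$, $i\ge1$, for a partition $\alpha$. We call $\alpha$ the *type* of $L$. The type of $L^\dagger$ is its transpose.

We identify $\alpha$ with its set of boxes $\{(i,j):1\le j\le\alpha_i\}$, ordered componentwise. The *content* of $(i,j)$ is $j-i$. A *corner* is a maximal box.

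A *tensor* is an element $\phi\in H^0(C\setminus p,L)\otimes H^0(C\setminus p,L^\dagger)$. Its *order* is the least total degree in its Laurent expansion in local coordinates $z,w$ at $(p,p)$. If the order is at least $k$, the degree $k$ part $\sum b_az^aw^{k-a}$ gives a sequence $b=(b_a)$, well defined up to a common scalar.

A tensor is *double* if it vanishes to order at least two along the diagonal. A nonzero double tensor has rank at least $3$, since two independent functions have nonzero Wronskian. Its leading coefficients satisfy
$$\sum b_a=\sum ab_a=0.\tag{1.1}$$
An *obstruction* is a nonzero double tensor of order $\ge0$. We call $(C,p)$ *$n$-unobstructed* if no $L$ has an obstruction of rank $\le n$.

Choose bases $s_i,t_j$ of the two factors with strictly decreasing orders. The space $T(L)$ of tensors of order $\ge0$ has basis $\{s_i\otimes t_j:(i,j)\in\alpha\}$, and
$$T(L)=\sum_aH^0(L(-ap))\otimes H^0(L^\dagger(ap)).$$
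Its nonzero elements have order at most $2g-2$.

For $N\ge g$, the pairs $(L,[\phi])$ with $\phi\in T(L)$ lie in the projective bundle over $\operatorname{Pic}^{g-1}(C)$ of lines in $H^0(L(Np))\otimes H^0(L^\dagger(Np))$. Conditions such as "order $\ge k$", "rank $\le n$" and "double" are closed in families. So being $n$-unobstructed is an open condition.

Normalize the Poincaré bundle at $p$. The duals of the two Picard bundles are then ample [ACGH, VII §2], and hence
$$\mathcal O(1)\text{ is ample on this projective bundle.}\tag{1.2}$$

Let $\mathcal P_g\to\mathcal M_{g,1}$ be the universal $\operatorname{Pic}^{g-1}$, of dimension $4g-2$. Let $\mathcal W^\mu_g\subset\mathcal P_g$ be the locus where the type contains $\mu$. Locally it is the preimage of a Schubert variety of codimension $|\mu|$, under the map to a Grassmannian given by $H^0(L(Np))\subset L(Np)/L(-Np)$.

We recall the first-order theory [ACG, XXI §5]. Let $\Sigma$ be the sheaf of differential operators of order $\le1$ on $L$ whose symbol vanishes at $p$. The conormal space to the Schubert cell is $T(L)$, and the codifferential is
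$$\mathsf P:T(L)\to T^*\mathcal P_g=H^0(K_C\otimes\Sigma^\vee),\qquad \mathsf P(s\otimes t)(D)=t\,Ds.$$
Its kernel consists of the double tensors. If $\phi$ vanishes on the diagonal, then $\mathsf P(\phi)$ is its normal derivative, which lies in $H^0(K_C^2(p))=T^*\mathcal M_{g,1}$. We call a point of $\mathcal P_g$ *regular* if $\mathsf P$ is injective.

Likewise, $\mathcal G^r_d$ is smooth of the expected dimension at $(C,A,V)$ if $V\otimes H^0(K_C-A)$ contains no nonzero double tensor. For an embedding, the space of these double tensors is $H^1(N_C)^\vee$. Such a tensor is an obstruction of rank $\le r+1$ for $L=A((g-1-d)p)$, for any $p$.

**Lemma 1.1.** *Suppose $\mu$ has fewer than $n$ rows. Let $Y$ be a component of $\mathcal W_g^\mu$ whose image $Z\subset\mathcal M_{g,1}$ contains an $n$-unobstructed curve. Then $\dim Y=4g-2-|\mu|$, and the general point of $Y$ is regular of type $\mu$. Moreover, either $Z=\mathcal M_{g,1}$ or $Y\to Z$ is generically finite.*

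*Proof.* Let $\bar\alpha\supseteq\mu$ consist of the first $n$ rows of the general type on $Y$. The map $\mathsf P$ is injective on the span of the boxes of $\bar\alpha$, and its image is conormal to $Y$. So $|\bar\alpha|\le\operatorname{codim}Y\le|\mu|$. This gives the first assertions.

Suppose $Z\neq\mathcal M_{g,1}$. Fix a general $(C,p)\in Z$ and a conormal vector $\xi\ne0$ to $Z$. For general $L$ in the fibre of $Y$ there is $\phi_L\in T(L)$ with $\mathsf P(\phi_L)=\xi$. On the closure of $\{(L,[\phi_L])\}$, the map $\phi\mapsto\mathsf P(\phi)/\xi$ is a section of $\mathcal O(1)$. It has no zero, because $(C,p)$ is $n$-unobstructed. By (1.2) the closure is finite. ∎

## 2. Subvarieties of small codimension

Let $\mathbb E$ be the Hodge bundle and $\lambda_i=c_i(\mathbb E)$.

**Theorem 2.1.** *Let $Z\subset\mathcal M_g$ be a subvariety of codimension $c\le g-3$. Then*
$$\int_{\overline Z}\lambda_g\lambda_1^{2g-3-c}>0\qquad\text{and}\qquad\int_{\overline Z}\lambda_g\lambda_{g-1}\lambda_1^{g-2-c}>0.$$
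*In particular $[Z]\ne0$ in $H^{2c}(\mathcal M_g)$.*

*Proof.* These numbers are the integrals over the smooth locus of $Z$ of the corresponding Chern forms of the Hodge metric ([Mu], [Ko, §5]).

At a point of Siegel space the cotangent space is $\operatorname{Sym}^2\mathbb E$. There the Chern forms of $\mathbb E$ agree with the invariant Chern forms of the dual tautological bundle on the compact dual, the Lagrangian Grassmannian. On that Grassmannian, $c_g$ and $c_gc_{g-1}$ are the classes of the Lagrangians containing a fixed isotropic subspace $P$ of dimension $1$ and $2$ respectively. The conormal space of this homogeneous submanifold is $P\cdot\mathbb E$.

The invariant representative of its class is the average of its translates under the compact group. At a point, it is therefore a positive multiple of the average, over $P\subset\mathbb E$, of the elementary positive forms defined by $\det(P\cdot\mathbb E)$. The form $c_1(\mathbb E)$ is Kähler. So both integrands are nonnegative.

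A general $C\in Z$ is not hyperelliptic, so $T_CZ$ embeds in the tangent space of Siegel space. It now suffices to find a plane $P\subset H^0(K_C)$ for which $P\cdot H^0(K_C)\to T_C^*Z$ is injective. Let $N\subset H^0(K_C^2)$ be the conormal space of $Z$, of dimension $c$.

The multiplication map $\mathbb PH^0(K_C)\times\mathbb PH^0(K_C)\to\mathbb PH^0(K_C^2)$ is finite, so the preimage of $\mathbb PN$ has dimension $\le c-1$. Hence $\omega_1H^0(K_C)\cap N=0$ for general $\omega_1$.

Let $D=\operatorname{div}\omega_1$ and $H=H^0(K_C)|_D$, a space of dimension $g-1$. By the general position theorem, a nonzero element of $H$ vanishes at no more than $g-2$ of the $2g-2$ points of $D$. So multiplication $\mathbb PH\times\mathbb PH\to\mathbb P(K_C^2|_D)$ is everywhere defined, and hence finite. Since $c-1<g-2$, a general $\omega_2$ satisfies $\omega_2H\cap N|_D=0$.

Suppose $\omega_1\eta_1+\omega_2\eta_2\in N$. Restricting to $D$ gives $\eta_2=a\omega_1$ for a scalar $a$. The choice of $\omega_1$ then gives $\eta_1=-a\omega_2$. So $P=\langle\omega_1,\omega_2\rangle$ has the required property.

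Finally, if $[Z]=0$, then $[\overline Z]$ is pushed forward from the normalization of the boundary [De, 8.2.8]. The class $\lambda_g\lambda_{g-1}$ vanishes there [Fa], which contradicts the second inequality. ∎

Let $\Delta\cong\mathcal M_{g-1,1}\times\mathcal M_{1,2}$ be the stratum of $\overline{\mathcal M}_{g,1}$ consisting of curves $C_1\cup_qE$, with $C_1$ and $E$ smooth, $E$ of genus one, and $p\in E$.

**Definition.** Fix $c\ge1$ and put $h=6c$. For $g\ge h$, a subvariety $Z\subset\mathcal M_{g,1}$ of codimension $\le c$ is *admissible* if one of the following holds:

* $g=h$;
* $g>h$, and $\overline Z\cap\Delta$ has a component that dominates $\mathcal M_{1,2}$ and whose projection to $\mathcal M_{g-1,1}$ has admissible closure.

By induction on $g$, a subvariety that contains an admissible subvariety is admissible.

**Proposition 2.2.** *For $g\ge h$, the preimage in $\mathcal M_{g,1}$ of any subvariety of $\mathcal M_g$ of codimension $\le c$ is admissible.*

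*Proof.* Let $\mathcal M^1_g$ be the space of curves with a nonzero tangent vector. Harer stability ([Har], in the range of [Bo]) says that for $3i\le2g-2$ the maps
$$H^i(\mathcal M_g)\to H^i(\mathcal M_g^1)\leftarrow H^i(\mathcal M^1_{g+1})$$
are isomorphisms. By Theorem 2.1 it suffices to prove the following: a subvariety $Z\subset\mathcal M_{g,1}$ of codimension $c'\le c$ whose class is nonzero on $\mathcal M_g^1$ is admissible. We use induction on $g$, and may assume $g>h$.

Fix a general $(E,p,q)$. Let $\iota:\mathcal M_{g-1,1}\to\overline{\mathcal M}_{g,1}$ be the map that attaches it. Plumbing the node gives the stabilization map $\mathcal M^1_{g-1}\to\mathcal M^1_g$. As a map to $\overline{\mathcal M}_{g,1}$, this is homotopic to the projection to $\mathcal M_{g-1,1}$ followed by $\iota$. So $\iota^*[\overline Z]$ is nonzero on $\mathcal M^1_{g-1}$.

Since $E$ is general, the components of $\iota^{-1}(\overline Z)$ have codimension $c'$, and they lie in components of $\overline Z\cap\Delta$ that dominate $\mathcal M_{1,2}$. The class $\iota^*[\overline Z]$ is a combination of their classes. So one of them has nonzero class on $\mathcal M^1_{g-1}$, and is admissible by induction. Hence $Z$ is admissible. ∎

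## 3. A bound for all types

**Proposition 3.1.** *Let $Z\subset\mathcal M_{g,1}$ have codimension at most $c\le g-3$. On a general member of $Z$, every type is contained in the union of $c$ antichains and $g$ further boxes.*

*Proof.* **Step 1: positivity.** Add a second marked point $o$, and let $Z_2\subset\overline{\mathcal M}_{g,2}$ be the closure of the preimage of $Z$. The Hodge bundle is nef, so $\lambda_g$ times any product of nef divisors is nonnegative on subvarieties [DPS].

Apply Theorem 2.1 to the image of $Z$ in $\mathcal M_g$. The projection formula then gives $\int_{Z_2}\lambda_gH^m>0$ for $H$ ample and $m=\dim Z_2-g$.

By [Ke, Theorem 0.4], each $\psi$-class is nef, and is big on every subvariety that meets the interior. So on $Z_2$ the class $\Psi=\psi_o+\psi_p$ is $\varepsilon H$ plus an effective $\mathbb Q$-divisor. Factoring $\Psi^m-(\varepsilon H)^m$ shows that $\int_{Z_2}\lambda_g\Psi^m>0$.

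**Step 2: a long chain.** Let $Y\subset Z_2$ be a subvariety. Cut its general curve at the nodes that separate $o$ from $p$. This gives *blocks* $(B_v,o_v,p_v)$ of genera $g_v\ge1$, and an inclusion $Y\subset\prod\overline{\mathcal M}_{g_v,2}$. Call $Y$ *large* if its codimension in this product is at most $c$. Put $\Psi_v=\psi_{o_v}+\psi_{p_v}$.

By Step 1 there are large $Y$ with
$$\int_Y\lambda_g\prod\Psi_v^{a_v}>0$$
for some exponents $a_v$. Choose one with the greatest number of blocks. Its general curve is of compact type, since $\lambda_g$ vanishes on the divisor of curves with a nonseparating node.

Let $\delta_i$ be the divisor of curves with a node separating $o$ from $p$, with genus $i$ on the side of $o$. Suppose $Y'$ is large and has more blocks than $Y$. We claim that $\lambda_g$ times any monomial in the $\delta_i$ and in the $\psi$-classes of the blocks of $Y'$ has integral zero on $Y'$.

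For monomials in the $\psi$-classes alone, this follows from maximality and nonnegativity. A factor $\delta_i$ either restricts to minus a sum of two $\psi$-classes, or cuts $Y'$ in large subvarieties with still more blocks. So the claim follows by induction on the number of such factors.

Define $2\theta_v$ as $\Psi_v$ minus the sum of the $\delta_i$ that subdivide block $v$. By the claim,
$$\int_Y\lambda_g\prod\theta_v^{a_v}>0.$$
On curves of compact type, $\theta_v$ is the pullback along the section $p_v-o_v$ of the symmetric theta class of the Jacobian of $B_v$, trivialized along the zero section [Hai]. On an abelian scheme of relative dimension $\gamma$, the $(\gamma+1)$-st power of this class vanishes. Therefore $a_v\le g_v$.

Call a block *plain* if, at a very general point of $Y$, it is smooth and $p_v-o_v$ is not torsion. If a block is not plain, then either $\theta_v=0$ on the compact type part of $Y$, or the section lies in a Jacobian factor of dimension less than $g_v$. In both cases $a_v\le g_v-1$.

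The codimension of $Y$ in the product is $\sum(2g_v-1-a_v)$. We conclude that
$$\sum_{\text{plain}}(g_v-1)+\sum_{\text{not plain}}g_v\le c.\tag{3.1}$$

**Step 3: limit series.** Let $\alpha$ be a type that occurs on the general member of $Z$. Degenerate within $Z_2$ to a very general point of $Y$, together with a line bundle $L$ whose type contains $\alpha$. After base change and insertion of rational chains, the series $|L(Np)|$ has a crude limit series $(L_B,V_B)$ [EH2]. Here $\dim V_B=N$ and the degree is $d=g-1+N$.

We need a form of Clifford's inequality. Take a component $B$ together with some tails attached to it, of total genus $\gamma$. Let $D$ be a divisor on $B$ that avoids the attaching points of these tails. Then
$$\dim\big(V_B\cap H^0(L_B(-D))\big)\ge x+1\ge1\ \Longrightarrow\ d-\deg D\ge x+\min(x,\gamma).\tag{3.2}$$

To prove this, use induction on the number of components. Consider a tail of genus $\gamma_l$ and an integer $i_l\le\min(x,\gamma_l)$. The inductive hypothesis on the tail and the compatibility condition at the node show that vanishing to order $2i_l$ at that node imposes at most $i_l$ conditions on $V_B$. Choose the $i_l$ with sum $\min(x,\sum\gamma_l)$, and impose these conditions. Clifford's theorem and Riemann–Roch on $B$ then give (3.2).

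Now let $B$ be a component on the path from $o$ to $p$, with entry point $o_B$ and exit point $p_B$. Let $\gamma$ be the genus of $B$ together with its tails off the path. Thus $\gamma$ is $g_v$ for some block, or $0$ for an inserted component. Let $G$ be the total genus preceding $B$.

Let $v_1>\dots>v_N$ and $w_1<\dots<w_N$ be the vanishing orders of $V_B$ at $p_B$ and $o_B$. Put
$$\alpha_i^+=v_i-d+G+\gamma+i-1,\qquad\alpha_i^-=G-w_i+i-1.$$
On the first component $\alpha^-_i\le0$, and on the last $\alpha^+_i\ge\alpha_i$. By compatibility, each $\alpha_i^-$ is at most the $\alpha_i^+$ of the preceding component. So the sets
$$S_B=\{(i,b):\alpha_i^-<b\le\alpha_i^+\}$$
cover $\alpha$.

Suppose $(j,b)\le(i,b')$ both lie in $S_B$, and put $x=i-j$ and $y=b'-b$. Consider
$$A=L_B\big(-(d-G-\gamma+b'-i+1)p_B-(G+j-b)o_B\big).$$
This bundle has degree $\gamma-1+x-y$, and at least $x+1$ independent sections coming from $V_B$. By (3.2), $x+y\le\gamma-1$. Thus chains in $S_B$ have at most $\gamma$ elements, so $S_B$ is a union of $\gamma$ antichains.

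Suppose the block is plain and $(i,b')$ is the top of a chain with $\gamma$ elements. Then $\deg A=2x$, and equality holds in Clifford's theorem. So $A$ is determined by $x\in\{0,\dots,\gamma-1\}$. Since $p_B-o_B$ is not torsion, $A$ determines $b'-i$, and this determines the maximal element $(i,b')$ of $S_B$.

For a plain block, therefore, $S_B$ is a union of $\gamma-1$ antichains and at most $\gamma$ boxes. The proposition follows from (3.1). ∎

*Proof of Theorem D.* If $c\ge g-2$, use Clifford's theorem. Otherwise let $a=h^0$ and $b=h^1$. After a twist, the type contains an $a\times b$ rectangle. This rectangle contains $\ell$ disjoint chains with $\ell(a+b-\ell)$ boxes in all. Each antichain meets each chain at most once, so Proposition 3.1 gives
$$\ell(a+b-\ell)\le\ell c+g.\tag{3.3}$$
For the last assertion take $\ell=r+1$. ∎

**Corollary 3.2.** *Let $h=6c$, and let $(C,p)$ be general in a subvariety of $\mathcal M_{h,1}$ of codimension $\le c$. For every $L$, the tensors of rank $\le n$ in $T(L)$ form a set of dimension at most $F(n,c)+14c$.*

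*Proof.* These tensors are the matrices of rank $\le n$ supported on the type $\alpha$. For an antidiagonal term order, each antichain of $n+1$ boxes gives the initial monomial of a vanishing minor. So the dimension is at most the largest size of a subset of $\alpha$ containing no such antichain. By Proposition 3.1 this is at most $nc+h$.

The dimension is also at most $|\alpha|$. Put $\ell=\lceil\sqrt h\rceil$. The first $\ell$ rows contain at most $\ell c+h$ boxes, and so do the first $\ell$ columns. By (3.3), every other box $(a,b)$ satisfies $a+b\le c+2\ell$. Hence
$$|\alpha|\le\tfrac12c^2+2\ell c+2h\le\tfrac12c^2+5c^{3/2}+14c.\qquad∎$$

## 4. Double tensors on an elliptic curve

Let $\mathcal J\to\mathcal M_{1,2}$ be the threefold of data $(E,p,q,M)$ with $M\in\operatorname{Pic}^0(E)$. An integer $j$ is *special* if $M\cong\mathcal O(j(p-q))$. In this section $p-q$ is not torsion, so at most one integer is special.

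We consider tensors in
$$H^0(E\setminus\{p,q\},M(q))\otimes H^0(E\setminus\{p,q\},M^{-1}(q)).$$
"Order" refers to $p$, and *depth* means minus the order at $q$. Let $s_a$ span $H^0(M(q+aq-ap))$, and let $t_a$ span $H^0(M^{-1}(q+aq-ap))$.

**Lemma 4.1.** *A nonzero double tensor $\phi$ of order $\ge k\ge0$ has depth $\ge k$. If its depth is $k$, then $\phi=\sum_a\gamma_as_a\otimes t_{k-a}$ for some scalars $\gamma_a$.*

*Proof.* If no integer is special, the $s_a$ and the $t_a$ are bases whose elements have order and depth $a$. The lemma is then immediate.

Suppose $j$ is special. Then $s_j$ and $s_{j-1}$ are multiples of one section $\sigma$, of order $j$ and depth $j-1$. We complete the basis with a section of order $j-1$ and depth $j$. We do the same on the second factor at $-j$, calling the first section $\sigma'$. In each basis the orders are distinct and the depths are distinct. So order and depth can be computed term by term.

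Suppose $\phi$ has depth $\le k$. Each of its terms then has order at least its depth. An added basis element could therefore only be paired with $\sigma$ or $\sigma'$. Such a product has order $-1$, so it does not occur. The remaining possible terms are the $s_a\otimes t_{k-a}$.

Among these, only those with $a=j$ or $a=j+k$ have depth less than $k$. So depth less than $k$ would force $\phi$ to have rank $\le2$, which is impossible. ∎

In the case of equality we call $\phi$ a *passage*. Its *input* $b\neq0$ is the sequence of coefficients of $z^{-a}w^{-(k-a)}$ at $q$. Its *output* $b^+$ is the sequence of coefficients of $z^aw^{k-a}$ at $p$. Both satisfy (1.1).

A sequence $b$ is *exceptional* if there is an integer $j$ such that $b_j=0$ and $b_{j+a}=b_{j+k-a}$ for all $a$.

**Proposition 4.2.** *Let $(E,p,q)$ be generic over $\overline{\mathbb Q}$. Consider a passage whose input is defined over a countable algebraically closed field $\mathbb F\subset\mathbb C$. Let $f$ be the transcendence degree over $\mathbb F$ of the point $(E,p,q,M)\in\mathcal J$.*

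*(a) We have $f\le2$. If $f=2$, then $b$ is exceptional and $b^+$ is not.*

*(b) If $f=1$, $b^+$ is exceptional and $b$ is not, then $b$ has at most $82$ nonzero entries.*

*Proof.* **Step 1: equations.** Write $E=\mathbb C/(\mathbb Z+\tau\mathbb Z)$, $q=0$, $p=u$ and $M=\mathcal O([m]-[0])$. Let $\vartheta$ be the odd theta function. Put
$$\zeta=\vartheta'/\vartheta,\qquad\kappa(z)=\vartheta(z-u)/\vartheta(z),\qquad x_a=m-au.$$
By Lemma 4.1,
$$\phi=\kappa(w)^k\sum_a\Big(\frac{\kappa(z)}{\kappa(w)}\Big)^aH_a(z,w),\qquad H_a=\gamma_a\,\vartheta(x_a-z)\,\vartheta(x_{a-k}+w).$$
We may take $b_a=H_a(0,0)$ and $b_a^+=H_a(u,u)$. Whenever $x_a$ is not a pole of the following elliptic function $R$, we have
$$b_a^+=b_aR(x_a),\qquad R(x)=\frac{\vartheta(x-u)\,\vartheta(x+(k+1)u)}{\vartheta(x)\,\vartheta(x+ku)}.\tag{4.1}$$

Since $\phi$ is double, on the diagonal we have
$$\sum H_a=0\qquad\text{and}\qquad(\kappa'/\kappa)\sum aH_a+\sum\partial_zH_a=0.$$
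So $\sum aH_a(z,z)$ vanishes at the poles $0$ and $u$ of $\kappa'/\kappa$. If it were nonzero, it would be a theta function with exactly two zeros, whose sum is $-ku$. Since $(k+1)u\ne0$, it vanishes identically. Thus
$$\sum H_a\text{ vanishes doubly on the diagonal, and }\sum aH_a\text{ vanishes on it.}\tag{4.2}$$
For $k=0$ and $x_a\ne0$ we also note that
$$H_a(z,z)=b_a\,\vartheta(z)^2\,\vartheta'(0)^{-2}\,\big(\wp(z)-\wp(x_a)\big).\tag{4.3}$$

The point $M$ is algebraic over $\mathbb F(E,p,q)$. This is clear if some integer is special. Otherwise $m$ is a zero of $\sum b_aR(m-au)$. This function of $m$ is not identically zero, since it has a pole at $au$ for the largest $a$ with $b_a\ne0$.

So $f\le2$, and $f=2$ means that $(E,p,q)$ is generic over $\mathbb F$.

**Step 2: part (a) when some integer is special.** Shift indices so that $m=0$. Then $b_0=b_k=0$. Conjugating over $\mathbb F$, we find passages with input $b$ for very general $(u,\tau)$. So the equations below hold identically. By their poles, the functions $\zeta(au)$ with $a>0$ are linearly independent, and so are the functions $\wp(au)$.

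Suppose $k\ge1$. Put $A=-\partial_zH_0(0,0)$ and $B=\partial_wH_k(0,0)$. These are nonzero multiples of $\gamma_0$ and $\gamma_k$. The first derivatives of (4.2) at the origin give
$$A=\sum b_a\zeta(au),\qquad B=\sum b_a\zeta((a-k)u),$$
$$\sum ab_a\zeta(au)=\sum(a-k)b_a\zeta((a-k)u),$$
where the sums are over $a\ne0,k$.

The last equation says that $e_a=b_{a+k}-b_a$ is odd in $a$. Then $b_a-b_{k-a}$ is $k$-periodic and finitely supported, so it is zero. Thus $b$ is exceptional, and $B=-A$.

If $A$ vanished, we would also have $b_a=b_{-a}$. Then $b$ would be periodic, hence zero. So $\gamma_0,\gamma_k\ne0$.

Suppose $k=0$. Then (4.2) and (4.3) give $\sum ab_a\wp(au)=0$, so $b_a=b_{-a}$ and $b$ is exceptional. They also give $\gamma_0\vartheta'(0)^2=-\sum b_a\wp(au)\ne0$.

In both cases the support of $b^+$ is invariant under $a\mapsto k-a$, and $b^+_0\ne0$. So $b^+$ is not exceptional.

**Step 3: Tate curves.** Let $\mathbb K=\mathbb C((t^{\mathbb R}))$ be the field of Hahn series, with valuation $v$. Put $U=t$ and $Q=t^\ell$, where $\ell$ is irrational and large compared with $k$ and the support of $b$.

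The Tate curve $(\mathbb K^*/Q^{\mathbb Z},U,1)$ is a generic point of $\mathcal M_{1,2}$ over $\mathbb C$, because the value group of its field of moduli has rational rank two. So a field embedding carries our data to this curve, with $M$ corresponding to some $X\in\mathbb K^*$. When $f=2$ we choose the embedding to be the identity on $\mathbb F$.

The coordinates $X,U,Q$ uniformize $\mathcal J$ locally, and rational functions on $\mathcal J$ have their usual expansions in these coordinates. Put $Y_{a,l}=XU^{-a}Q^l$ for $a,l\in\mathbb Z$. The numbers $v(Y_{a,l})$ are distinct.

**Step 4: part (a) when no integer is special.** We show that $f=2$ is impossible.

If $k=0$, then (4.2) and (4.3) give
$$\sum_{a,l}b_a\frac{Y_{a,l}}{(1-Y_{a,l})^2}\,(1,a)=0.$$
The terms of least valuation are those with $|v(Y_{a,l})|$ least, so there are at most two. If there are two, their indices $a$ differ. Otherwise the minimum would be $\ell/2$, and it would be attained for every $a$ in the support. So these terms cannot cancel, a contradiction.

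Let $k\ge1$. Expanding (4.2) at the origin gives
$$\sum b_a\zeta(x_a)=\sum b_a\zeta(x_{a-k})=0,\qquad\sum ab_a\zeta(x_a)=\sum ab_a\zeta(x_{a-k}),$$
$$\sum b_a(\vartheta''/\vartheta)(x_a)=\sum b_a(\vartheta''/\vartheta)(x_{a-k}).$$
By the heat equation, these imply that the form
$$\Omega=\sum e_a\,d\log\vartheta(m-au\mid\tau),\qquad e_a=b_{a+k}-b_a,$$
vanishes at our point in all three directions $m,u,\tau$.

Here $e\neq0$, and $\sum a^ie_a=0$ for $i=0,1,2$ by (1.1). So $\Omega$ is an $\mathbb F$-linear combination of logarithmic differentials of the rational functions
$$\frac{\vartheta(x_a)\vartheta(x_{a+2})^3}{\vartheta(x_{a+1})^3\vartheta(x_{a+3})}=\frac{\wp(x_{a+1})-\wp(u)}{\wp(x_{a+2})-\wp(u)}.$$
Its vanishing therefore transfers to $\mathbb K$. By the product formula for $\vartheta$, it gives
$$\sum_{a,l}e_a\,\eta_{a,l}\,(1,-a,l)\in\mathbb C^3,\qquad\eta_{a,l}=\begin{cases}Y_{a,l}/(1-Y_{a,l})&\text{if }v(Y_{a,l})\ge0,\\ 1/(1-Y_{a,l})&\text{if }v(Y_{a,l})<0.\end{cases}\tag{4.4}$$

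Suppose no term with $e_a\neq0$ has $v(Y_{a,l})=0$. Then the sum has positive valuation, so it is zero. But there are at most two terms of least valuation, and their vectors $(1,-a,l)$ are independent. This is impossible.

After reindexing we may therefore assume $v(X)=0$ and $e_0\ne0$. Let $A=\max\{|a|:e_a\ne0\}\ge1$ and $y=QU^{-A}$. Each term of (4.4) with $(a,l)\ne(0,0)$ is a power series in $U,y$ without constant term, with coefficients in $\mathbb C[X^{\pm1}]$.

The first coordinate of (4.4) shows that the residue of $X$ is not $1$. By the implicit function theorem, it then shows that $X\in\mathbb C[[U,y]]$. The map $\mathbb C[[U,y]]\to\mathbb K$ is injective, so all of (4.4) holds as an identity of power series.

Set $U=0$. Only the terms $(0,0)$ and $\pm(A,1)$ survive. Write $\eta_0$ and $\eta_\pm$ for them; the latter correspond to $Y_\pm=Xy^{\pm1}$. The first and third coordinates give
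$$e_0\eta_0+e_A\eta_++e_{-A}\eta_-\in\mathbb C,\qquad e_A\eta_+-e_{-A}\eta_-\in\mathbb C.$$
The series $\eta_\pm$ are nonconstant, so $e_A$ and $e_{-A}$ are both nonzero. Thus $\eta_0,\eta_+,\eta_-$ are nonconstant affine functions of one another, and $Y_\pm$ are Möbius functions of $X$. Since $Y_+Y_-=X^2$, both are constant multiples of $X$. Then $y$ is constant, which is absurd. This proves (a).

**Step 5: part (b).** Shift indices so that $b_0^+=0$ and $b^+_a=b^+_{k-a}$. Since $R(x)=R(-x-ku)$, we have
$$R(x_a)/R(x_{k-a})=\chi(au),\qquad\text{where }\chi(z)=R(m-z)/R(-m-z).$$

Suppose $2m=0$ in $E$, so that $\chi=1$. If $m\ne0$, then (4.1) shows that $b$ is exceptional. If $m=0$, then $b_0=b_k=0$, and (4.1) gives $b_a=b_{k-a}$ for $a\ne-1,k+1$. The remaining equality follows from (1.1), so again $b$ is exceptional. Hence $2m\neq0$.

The zero divisor $[u]+[-(k+1)u]$ of $R$ is not invariant under any nonzero translation. So $\chi$ is nonconstant, of degree at most $4$.

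Discard the at most $8$ indices $a$ for which $x_a$ or $x_{k-a}$ is a zero or pole of $R$. For the other $a$ in the support of $b$, we have $\chi(au)=b_{k-a}/b_a\in\mathbb F$. The $\mathbb F$-closure of our point is a curve in $\mathcal J$ along which these rational functions are constant. By Step 1, its tangent vector has nonzero projection to $\mathcal M_{1,2}$.

Pass to the Tate curve, with coordinate $Z$, and put $D=Z\partial_Z$. The tangent vector becomes
$$\partial=\xi_1X\partial_X+\xi_2U\partial_U+\xi_3Q\partial_Q,\qquad(\xi_2,\xi_3)\ne(0,0).$$
Put $W=\partial\chi/D\chi$. For each remaining index $a$, the equation $\partial(\chi(U^a))=0$ shows that either $U^a$ is a ramification point of $\chi$, or
$$W(U^a)=-a\xi_2.\tag{4.5}$$

The poles of $W$ are bounded by the ramification divisor of $\chi$, which has degree $\le8$. Also $W(QZ)=W(Z)-\xi_3$. So $DW$ is an elliptic function with at most $16$ poles. If $DW=0$, then $W$ is constant, $\xi_3=0$ and $\xi_2\neq0$. In that case (4.5) has at most one solution, and we are done.

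Otherwise take a fundamental annulus containing all the relevant $U^a$. Remove the at most $24$ circles $v(Z)=\text{const}$ that contain a zero of $DW$ or a ramification point of $\chi$. Each circle contains at most one $U^a$.

On each of the at most $25$ remaining annuli, $W$ is a Laurent series and $DW$ has no zero. So one monomial dominates $DW$ there. Nonzero integers have valuation zero, so
$$W=w_0+w_1Z^j(1+\varepsilon(Z)),\qquad j\ne0,\quad w_1\neq0,\quad v(\varepsilon(Z))>0.$$
For three indices $a_1<a_2<a_3$ in this annulus, the differences $W(U^{a_1})-W(U^{a_2})$ and $W(U^{a_2})-W(U^{a_3})$ have different valuations. If all three satisfied (4.5), both differences would have valuation $v(\xi_2)$. So each annulus contains at most two solutions.

The support of $b$ therefore has at most $8+24+50=82$ elements. ∎

## 5. Proof of Theorem A

Extend $\mathcal P_g$ over $\mathcal M_{g,1}\cup\Delta$ by the line bundles on $C_1\cup_qE$ with restrictions $(L_1,M(q))$, where $\deg L_1=g-2$ and $\deg M=0$. The result $\overline{\mathcal P}_g$ is smooth and proper over $\mathcal M_{g,1}\cup\Delta$. Its boundary is $\mathcal P_{g-1}\times\mathcal J$.

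Let $\pi$ be the universal curve over $\overline{\mathcal P}_g$. Let $\mathcal L$ be the Poincaré bundle and $\mathcal E$ the divisor swept out by the elliptic components. Put
$$\mathcal L^\dagger=\omega_\pi\otimes\mathcal L^{-1}(-\mathcal E),\qquad\mathcal L_a=\mathcal L(-ap-a\mathcal E),$$
and define $\mathcal L_a^\dagger$ similarly. On a boundary curve, $\mathcal L^\dagger$ restricts to $(L_1^\dagger,M^{-1}(q))$, and $\mathcal L_a$ restricts to $(L_1(-aq),M(q+aq-ap))$. If $a$ is not special, then $M(aq-ap)$ has no cohomology. In that case restriction to $C_1$ gives
$$R\Gamma(C_1\cup E,\mathcal L_a)=R\Gamma(C_1,L_1(-aq)).\tag{5.1}$$

Fix $n$. For a smooth $(C,p)$ and $k\ge0$, let $X_{k,0}$ be the projective scheme of pairs $(L,[\phi])$ with $\phi$ an obstruction of rank $\le n$ and order $\ge k$. Let $X_{k,1}\subset X_{k,0}$ be the closed subset where the degree $k$ part of $\phi$ is exceptional; this includes the case where it is zero. Put $\varphi(x)=x+\min(x,82)$, and define
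$$\Pi(C,p)=\max\{\varphi(\dim X_{k,\epsilon})+\epsilon+164k\ :\ X_{k,\epsilon}\ne\emptyset\}.$$
This function is upper semicontinuous. It equals $-\infty$ on $n$-unobstructed curves and is nonnegative elsewhere. Write $\Pi(Z)$ for its general value on a subvariety $Z$.

**Lemma 5.1.** *Let $Z\subset\mathcal M_{g,1}$ satisfy $\Pi(Z)\ge0$, and let $C_1\cup_qE\in\overline Z\cap\Delta$ with $p-q$ not torsion. Then $\Pi(C_1,q)\ge\Pi(Z)-3$. If $(E,p,q)$ is generic over a countable algebraically closed field $\mathbb F_0$ over which $(C_1,q)$ is defined, then $\Pi(C_1,q)\ge\Pi(Z)+1$.*

*Proof.* Choose a family over $\mathbb C[[t]]$ with this special fibre and with generic fibre in $Z$. We make finite base changes freely. On the generic fibre choose a component $X$ of some $X_{k,\epsilon}$, of dimension $D$, such that
$$\Pi_0:=\varphi(D)+\epsilon+164k\ge\Pi(Z).$$

Pick a boundary point in the closure of the image of $X$ in $\overline{\mathcal P}_g$. Take $N$ large, so that $\pm N$ are not special near this point. Over a neighbourhood of the point, take the closure of $X$ in $\mathbb P(\pi_*\mathcal L_{-N}\otimes\pi_*\mathcal L^\dagger_{-N})$. By (5.1), a component of its special fibre is a $D$-dimensional family $X'$ of triples $(L_1,[\phi_1],M)$. Here $\phi_1$ is a nonzero double tensor of rank $\le n$ on $C_1$.

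Each triple is the limit of some point $\phi$ of $X$. A suitable scalar multiple of $\phi$ also has a nonzero limit $\phi_E$ on $E$. This tensor is double and has order $\ge k$. If $\epsilon=1$, its degree $k$ part at $p$ is exceptional.

We compare $\phi_1$ and $\phi_E$ at the node $zz'=t^e$. In local frames of $\mathcal L$ and $\mathcal L^\dagger$, write $\phi=\sum f_{ij}(t)z^iw^j$. Then $\phi_1$ consists of the terms that minimize $v(f_{ij})$. The tensor $\phi_E$ consists of the terms that minimize $v(f_{ij})+e(i+j)$, with $z^iw^j$ replaced by $z'^{-i}w'^{-j}$.

It follows that $\operatorname{depth}\phi_E\le\operatorname{ord}\phi_1$, and that in case of equality the coefficients in that degree agree up to a scalar. By Lemma 4.1, $\operatorname{ord}\phi_1\ge k$. If $\operatorname{ord}\phi_1=k$, then $\phi_E$ is a passage whose input is the leading part of $\phi_1$.

The image of $X'$ in $X_{k,0}(C_1,q)$ has dimension at least $\max(D-1,0)$. This gives $\Pi(C_1,q)\ge\Pi_0-3$. If the image lies in $X_{k+1,0}(C_1,q)$, it also gives the second assertion.

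Otherwise take a very general point $(x,M)\in X'$, where $x=(L_1,[\phi_1])$. Let $X''$ be the Zariski closure of $x$ over $\mathbb F_0$, and put $\mathbb F=\overline{\mathbb F_0(x)}$. The data $(E,p,q,M,x)$ have transcendence degree at least $D+2$ over $\mathbb F_0$. So, with $f$ as in Proposition 4.2,
$$\dim X''\ge D+2-f.$$
Let $\epsilon'=1$ if the input is exceptional, and $\epsilon'=0$ otherwise. Then $X''\subset X_{k,\epsilon'}(C_1,q)$.

If $f=2$, Proposition 4.2(a) gives $\epsilon'=1$ and $\epsilon=0$, so $\Pi(C_1,q)\ge\Pi_0+1$. The same inequality is immediate if $f=0$, or if $f=1$ and $\epsilon'\ge\epsilon$.

The remaining case is $f=1$, $\epsilon=1$ and $\epsilon'=0$. If $D<82$, then $\varphi(D+1)=\varphi(D)+2$, which suffices. Suppose $D\ge82$. By Proposition 4.2(b), the set $X''\cap X_{k+1,0}$ is cut out of $X''$ by at most $82$ leading coefficients. These are sections of $\mathcal O(1)$. By (1.2), $\dim X_{k+1,0}(C_1,q)\ge D-81\ge1$. Hence
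$$\Pi(C_1,q)\ge\varphi(D)-162+164(k+1)=\Pi_0+1.\qquad∎$$

**Theorem 5.2.** *If $g\ge F(n,c)+2000c$, then the general point of every admissible $Z\subset\mathcal M_{g,1}$ is $n$-unobstructed.*

*Proof.* Suppose $\Pi(Z)\ge0$. Admissibility gives subvarieties $Z=Z_g,Z_{g-1},\dots,Z_h$, together with components $D_i$ of $\overline Z_i\cap\Delta$ that dominate both $Z_{i-1}$ and $\mathcal M_{1,2}$. The codimension of $D_i$ in $\Delta$ equals the codimension of $Z_i$. So at each step there are two possibilities:

* $D_i=Z_{i-1}\times\mathcal M_{1,2}$, and the codimension is unchanged;
* $\operatorname{codim}Z_{i-1}<\operatorname{codim}Z_i$.

The second occurs at most $c$ times. Apply Lemma 5.1 at a very general point of $D_i$. In the first case $\Pi$ increases by at least $1$, and in the second it decreases by at most $3$. Hence
$$\Pi(Z_h)\ge g-h-4c.$$

In genus $h$, the line bundle varies in $h$ dimensions and orders are at most $2h-2$. So Corollary 3.2 gives
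$$\Pi(Z_h)\le h+F(n,c)+14c+83+164(2h-2).$$
Since $h=6c$, these inequalities give $g\le F(n,c)+1998c$, a contradiction. ∎

If $F(r,c)=rc$, then $r\le6c$. Using this, one checks that $F(r+2,c+1)\le F(r,c)+13c$ in all cases. So $(*)$ implies
$$g-2(c+1)\ \ge\ F(r+2,c+1)+2000(c+1).\tag{5.2}$$

*Proof of Theorem A.* Consider the curves $C$ for which some $H^0(A)\otimes H^0(K_C-A)$ contains a nonzero double tensor of rank $\le r+1$. They form a closed subset of $\mathcal M_g$. By Proposition 2.2, Theorem 5.2 and (5.2), it has no component of codimension $\le c$. The theorem now follows from the first-order theory recalled in §1. ∎

## 6. Irreducibility

### The boundary of $\mathcal W^\mu_g$

Let $\mathcal J_j\subset\mathcal J$ be the section on which $j$ is special. For $|j-j'|\ge2$, let $\mathcal J_{j,j'}\subset\mathcal J_j\cap\mathcal J_{j'}$ be the locus where $p-q$ has exact order $|j-j'|$. This is the irreducible modular curve $Y_1(|j-j'|)$, and the two sections meet transversally along it.

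Call a box *special* if its content is special. Two consecutive integers are never both special, since $p\neq q$.

**Lemma 6.1.** *Let $y=(L_1,M)$ be a boundary point of $\overline{\mathcal P}_g$. Let $\nu$ be obtained from $\mu$ by deleting its special corners.*

*(a) If $y\in\overline{\mathcal W^\mu_g}$, then $L_1\in\mathcal W^\nu_{g-1}$.*

*(b) Suppose $\mu$ has at most two special corners. Suppose $L_1$ is regular, and its type is $\nu$, or $\nu$ together with one of those corners. Then $\overline{\mathcal W^\mu_g}$ is smooth at $y$. Near $y$ it contains $\mathcal W^\nu_{g-1}\times\bigcap_j\mathcal J_j$, where $j$ runs over the contents of the special corners (an empty intersection is $\mathcal J$).*

*(c) If in addition no box that can be added to $\mu$ is special, then the points of $\mathcal W^\mu_g$ near $y$ are regular of type $\mu$.*

*Proof.* Work near $y$, and let $t$ be an equation of the boundary. For nonspecial $a<a'$, (5.1) shows that $R\pi_*(\mathcal L_a/\mathcal L_{a'})$ is a vector bundle in degree zero. It is the bundle of jets at $p$ where $t\ne0$, and of jets of $L_1$ at $q$ where $t=0$.

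Take $N$ large with $\pm N$ nonspecial. We obtain a subbundle $\mathcal A=\pi_*\mathcal L_{-N}$ of $\pi_*(\mathcal L_{-N}/\mathcal L_N)$, and a partial flag $\mathcal F_a=\pi_*(\mathcal L_a/\mathcal L_N)$ indexed by the nonspecial $a$.

The Schubert conditions of a partition involve only the contents of its corners, and the corners of $\nu$ are not special. So $\mathcal A$ and the partial flag define a Schubert scheme $S$ extending $\mathcal W^\nu_g$, with boundary $\mathcal W^\nu_{g-1}\times\mathcal J$. This proves (a).

Next we describe the missing member of the flag at a special $j$. For $t\ne0$ it is a line in the rank two bundle $\mathcal F_{j-1}/\mathcal F_{j+1}$. Consider the sequence
$$0\to\mathcal L_a(-p)|_{\mathcal E}\to\mathcal L_a/\mathcal L_{a+1}\to\mathcal L_a|_p\to0,$$
whose first term restricts to $M((a+1)(q-p))$ on $E$.

For $a=j$, it shows that $R\pi_*(\mathcal L_j/\mathcal L_{j+1})$ is a line bundle. For $a=j-1$, the first term has $\pi_*=0$, and its $R^1\pi_*$ is a line bundle on the smooth codimension two locus $\mathcal P_{g-1}\times\mathcal J_j$. The middle term has $R^1\pi_*=0$, being a quotient of $\mathcal L_{j-1}/\mathcal L_{j+1}$. So $\pi_*(\mathcal L_{j-1}/\mathcal L_j)$ is isomorphic to the ideal $I$ of that locus.

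We obtain an exact sequence
$$0\to\mathcal O\to\mathcal F_{j-1}/\mathcal F_{j+1}\to I\to0,$$
which must be the Koszul resolution. At $t=0$ the image of $\mathcal O$ lies in the jets of order $j$. Choose a frame whose second vector spans those jets at $t=0$. After rescaling the frame, the missing line is $(t:m_j)$, where $I=(t,m_j)$.

Assume the hypotheses of (b). At $y$, the dimensions of the spaces $\mathcal A\cap\mathcal F_a$ are those of type $\nu$. So $y$ maps into the open orbit, in the Schubert variety of $\nu$, of the stabilizer of the partial flag. Since $L_1$ is regular, $S$ and its boundary are smooth of the expected dimensions at $y$.

On $S$, each special corner, of content $j$, gives a line
$$(\mathcal A\cap\mathcal F_{j-1})/(\mathcal A\cap\mathcal F_{j+1})=(x_j:x_j').$$
On the boundary, $x_j=0$ exactly when the type of $L_1$ contains that corner. Where $t\ne0$, the scheme $\mathcal W^\mu_g$ is cut out of $S$ by the equations
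$$x_jm_j=x_j't.\tag{6.1}$$

The differentials $dt$ and $dm_j$ are independent on $S$, and at most one $x_j$ vanishes at $y$. So (6.1) defines a smooth subscheme of the expected dimension. Its intersection with $t=0$ has smaller dimension, because no $x_j$ vanishes identically on the boundary of $S$. It is therefore the closure of $\mathcal W_g^\mu$. This proves (b).

For (c), a nearby point of type larger than $\mu$ would contain an addable box, of some nonspecial content $a$. Then $\mathcal A\cap\mathcal F_a$ would be larger there than at $y$, which is impossible. At a point of type $\mu$, smoothness of the Schubert scheme in the expected codimension is the same as regularity. ∎

Call a component of $\mathcal W^\mu_g$ *admissible* if its image in $\mathcal M_{g,1}$ is admissible.

**Lemma 6.2.** *Let $g\ge h=6c$ and $0\le e=|\mu|-g\le c$. Suppose $\mu$ contains either the rectangle with $2$ rows and $c+1$ columns, or the square of side $\lceil2\sqrt c\rceil+1$. Then $\mathcal W^\mu_g$ has an admissible component.*

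*Proof.* Call a regular point of type $\nu$ *good* if it is isolated in its fibre of $\mathcal W^\nu$ over the moduli of pointed curves. Lemma 6.1 and semicontinuity of fibre dimension turn a good point into a good point in genus one higher, in two ways.

* A *single step* adds any one addable box. It uses a very general point of $\mathcal J_j$.
* A *double step* adds two boxes, of contents $j$ and $j'$. It uses a point of $\mathcal J_{j,j'}$. It is allowed if no other corner, and no addable box, of the new partition is special.

We first construct a good point of some type $\nu\subset\mu$ in genus $|\nu|-e\le h$.

In the first case, take a hyperelliptic curve of genus $e+2$, a general point, and the appropriate twist of the $g^1_2$. The type is the rectangle with $2$ rows and $e+1$ columns. The point is isolated in its fibre, and it is regular because all tensors in $T(L)$ have rank $\le2$.

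In the second case, start with the trivial bundle in genus one, of type $(1)$. To pass from the square of side $k$ to the square of side $k+1$, add the pairs of boxes of contents $\pm j$ for $j=k,k-1,\dots,1$, and then the diagonal box. All corners and addable boxes that occur have content at most $k+1$ in absolute value. So a pair can be added in a double step if $3j>k+1$.

This holds for at least half of the $k$ pairs, and those pairs come first. Add the other boxes by single steps. In this way we complete $e$ double steps inside the given square, in genus at most $4e+1\le h$.

Now add the remaining boxes of $\mu$ by single steps. Let $Y_i$ be the component through the good point in genus $i$. The image of $Y_h$ in $\mathcal M_{h,1}$ has codimension $e\le c$. For $i>h$, the closure of $Y_i$ contains $Y_{i-1}\times\mathcal J_j$ for some $j$. So $Y_g$ is admissible. ∎

### Proof of Theorem B

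Put $c_0=-\rho$, $c=c_0+1$ and $n=r+2$. Admissibility refers to this $c$. Let $\Lambda$ be the rectangle with $a=r+1$ rows and $s=g-d+r\ge a$ columns, so that $as=g+c_0$. By (5.2) and Theorem 5.2, Lemma 1.1 applies to every admissible component of $\mathcal W^\mu_{g'}$ with $\mu\subset\Lambda$ and $g'\ge g-2c$.

We first check that every partition obtained from $\Lambda$ by deleting at most $3c$ boxes contains one of the two shapes of Lemma 6.2.

* Suppose $F(r,c_0)=rc_0$. Then $a\le7c_0$ and $a(s-c_0)\ge5000c_0$. Deleting the box $(2,c+1)$ requires deleting $(a-1)(s-c)\ge a(s-c_0)/4>3c$ boxes.
* Otherwise $a>\frac12c_0+5\sqrt{c_0}+1$, so $m=\lceil2\sqrt c\rceil+1$ is at most $4a/5$. Deleting the box $(m,m)$ requires deleting at least $as/25>3c$ boxes.

The *midpoint* of a partition is the average of the largest and smallest contents of its corners. Call the partition *balanced* if its midpoint is the content of a corner. If a balanced partition contains a $2\times2$ square, then deleting that corner leaves the midpoint unchanged and gives an unbalanced partition.

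**Claim.** *Let $\mu\subset\Lambda$ and $g'\le g$, and suppose $e=|\mu|-g'$ satisfies $-1\le e\le c_0$. Assume that one of the following holds:*

* *$g-g'\le2(c_0-e)$;*
* *$g-g'=2(c_0-e)+1$, $e\ge0$, and $\mu$ is unbalanced.*

*Then $\mathcal W^\mu_{g'}$ has at most one admissible component.*

In these cases $g'\ge g-2c$, and $\mu$ lacks at most $3c$ boxes of $\Lambda$. We prove the claim by induction on $g'$.

*The case $e=-1$.* By Lemma 1.1, every admissible component dominates $\mathcal M_{g',1}$. On a general pointed curve, the fibre of $\mathcal W^\mu_{g'}$ is the image of a one-dimensional space of linear series with imposed ramification; take the number of sections to be the number of nonzero rows of $\mu$. This space is connected [Os] and normal [COP], hence irreducible. So the dominant component is unique.

Now let $e\ge0$, so that $g'-1\ge g-2c$.

*A reference component.* By Lemma 6.2, $\mathcal W^\mu_{g'-1}$ has an admissible component $Y_0$. By Lemma 6.1(b), $Y_0\times\mathcal J$ lies in the closure of a unique component $Y^*$ of $\mathcal W^\mu_{g'}$.

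Let $\square$ be any corner of $\mu$, of content $j$. Apply Lemma 6.1(b) at a very general point of $Y_0\times\mathcal J_j$. It shows that
$$\overline{Y^*}\supset Y_1^*\times\mathcal J_j,\tag{6.2}$$
where $Y_1^*$ is the component of $\mathcal W_{g'-1}^{\mu-\square}$ containing $Y_0$. This component is admissible.

*An arbitrary admissible component $Y$.* By admissibility and properness, the boundary of $\overline Y$ has a component $D$ that dominates $\mathcal M_{1,2}$ and whose image in $\mathcal M_{g'-1,1}$ has admissible closure. At a very general point of $D$, at most one integer is special. By Lemma 6.1(a) and the dimensions given by Lemma 1.1, one of the following holds:

* $D=Y_1\times\mathcal J$, with $Y_1$ an admissible component of $\mathcal W^\mu_{g'-1}$;
* $D=Y_1\times\mathcal J_j$, with $Y_1$ an admissible component of $\mathcal W^{\mu-\square}_{g'-1}$, for a corner $\square$ of content $j$.

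In the first case, the argument for (6.2) shows that $\overline Y$ also contains a divisor of the second kind. So we may assume the second case. We compare it with (6.2) for the same corner.

Suppose $j$ is the midpoint of $\mu$. Then $\mu$ is balanced and $\mu-\square$ is unbalanced, so the inductive hypothesis gives $Y_1=Y_1^*$. By Lemma 6.1(b), $\overline{\mathcal W^\mu_{g'}}$ is smooth at a very general point of $Y_1\times\mathcal J_j$. Hence $Y=Y^*$.

Otherwise let $\square'$ be the corner whose content $j'$ is farthest from $j$. On $\mathcal J_{j,j'}$, the only special corners of $\mu$ are $\square$ and $\square'$. Apply Lemma 6.1(b) at general points of $Y_1\times\mathcal J_{j,j'}$ and of $Y_1^*\times\mathcal J_{j,j'}$. We get
$$\overline Y\supset Y_2\times\mathcal J_{j,j'},\qquad\overline{Y^*}\supset Y_2^*\times\mathcal J_{j,j'},$$
where $Y_2\supset Y_1$ and $Y_2^*\supset Y_1^*$ are components of $\mathcal W_{g'-1}^{\mu-\square-\square'}$.

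Both components are admissible. The inductive hypothesis, with $e-1$ in place of $e$, gives $Y_2=Y_2^*$. By Lemma 6.1(b), $\overline{\mathcal W^\mu_{g'}}$ is smooth at a general point of $Y_2\times\mathcal J_{j,j'}$. Hence again $Y=Y^*$. This proves the claim.

Finally, twisting by $(g-1-d)p$ identifies $\mathcal W^\Lambda_g$ with the pullback to $\mathcal M_{g,1}$ of the universal $W^r_d$. It is nonempty by Lemma 6.2.

By Steffen's theorem [St], every component of $\mathcal M^r_{g,d}$ has codimension at most $c_0$. By Proposition 2.2, every component is therefore dominated by an admissible component of $\mathcal W_g^\Lambda$. By the claim there is only one admissible component, so $\mathcal M^r_{g,d}$ is irreducible.

By Lemma 1.1, that component has dimension $3g-2-c_0$. So the codimension of $\mathcal M^r_{g,d}$ is also at least $c_0$. ∎

## References

[ACG] E. Arbarello, M. Cornalba, P. Griffiths, *Geometry of Algebraic Curves II*, Springer, 2011.

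[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of Algebraic Curves I*, Springer, 1985.

[AHK] A. Auel, R. Haburcak, A. L. Knutsen, Distinguishing Brill–Noether loci, arXiv:2406.19993.

[Bo] S. Boldsen, Improved homological stability for the mapping class group with integral or twisted coefficients, *Math. Z.* 270 (2012).

[COP] M. Chan, B. Osserman, N. Pflueger, The Gieseker–Petri theorem and imposed ramification, arXiv:1804.00178.

[De] P. Deligne, Théorie de Hodge III, *Publ. Math. IHÉS* 44 (1974).

[DPS] J.-P. Demailly, T. Peternell, M. Schneider, Compact complex manifolds with numerically effective tangent bundles, *J. Algebraic Geom.* 3 (1994).

[Ed] D. Edidin, Brill–Noether theory in codimension-two, *J. Algebraic Geom.* 2 (1993).

[EH1] D. Eisenbud, J. Harris, A simpler proof of the Gieseker–Petri theorem on special divisors, *Invent. Math.* 74 (1983).

[EH2] D. Eisenbud, J. Harris, Limit linear series: basic theory, *Invent. Math.* 85 (1986).

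[EH3] D. Eisenbud, J. Harris, Irreducibility of some families of linear series with Brill–Noether number −1, *Ann. Sci. ÉNS* 22 (1989).

[Fa] C. Faber, A conjectural description of the tautological ring of the moduli space of curves, in *Moduli of Curves and Abelian Varieties*, Vieweg, 1999.

[Ha] J. Harris, Brill–Noether theory, *Surveys in Differential Geometry* XIV (2009).

[Hai] R. Hain, Normal functions and the geometry of moduli spaces of curves, in *Handbook of Moduli I*, 2013.

[Har] J. Harer, Stability of the homology of the mapping class groups of orientable surfaces, *Ann. of Math.* 121 (1985).

[HM] J. Harris, I. Morrison, *Moduli of Curves*, Springer, 1998.

[HT] R. Haburcak, M. Teixidor i Bigas, Some reducible and irreducible Brill–Noether loci, arXiv:2503.16255.

[Ke] S. Keel, Basepoint freeness for nef and big line bundles in positive characteristic, *Ann. of Math.* 149 (1999).

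[Ko] J. Kollár, Subadditivity of the Kodaira dimension: fibers of general type, *Adv. Stud. Pure Math.* 10 (1987).

[KS] S. Keel, L. Sadun, Oort's conjecture for $A_g\otimes\mathbb C$, *J. Amer. Math. Soc.* 16 (2003).

[Mu] D. Mumford, Hirzebruch's proportionality theorem in the non-compact case, *Invent. Math.* 42 (1977).

[Os] B. Osserman, Connectedness of Brill–Noether loci via degenerations, arXiv:1702.06967.

[Pf1] N. Pflueger, On linear series with negative Brill–Noether number, arXiv:1311.5845.

[Pf2] N. Pflueger, Linear series with $\rho<0$ via thrifty Lego building, *J. Reine Angew. Math.* 797 (2023).

[St] F. Steffen, A generalized principal ideal theorem with an application to Brill–Noether theory, *Invent. Math.* 132 (1998).

[Vo] I. Vogt, Recent advances in Brill–Noether theory and the geometry of Brill–Noether curves, arXiv:2602.03660.
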